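# Sharp Faber–Krahn and Keller inequalities for planar Dirac operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Faber–Krahn conjecture of Duran, Mas and Sanz-Perela for quantum dot Dirac operators and $\bar\partial$-Robin Laplacians. The result holds for every boundary parameter in the conjecture, every nonnegative mass, and domains of any connectivity, with a remainder quadratic in the Fraenkel asymmetry. The same argument determines the critical constant in the Keller inequality for the planar Dirac operator. The proof uses a spinor-dependent weight, resembling that of Frank and Loss, on the boundary of an area-type minimizing set.

## 1. Problems and results

We identify $\mathbb R^2$ with $\mathbb C$ and write $\bar\partial=\frac12(\partial_1+i\partial_2)$ and $\partial=\frac12(\partial_1-i\partial_2)$. The Dirac operator of mass $m\ge0$ is
$$\mathcal D_m=\begin{pmatrix}m&-2i\partial\\-2i\bar\partial&-m\end{pmatrix}.$$

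### The Faber–Krahn problem

Let $\Omega$ be a bounded $C^2$ domain with outer normal $\nu\in\mathbb C$ and area $\pi R^2$. For $\theta\in(-\frac\pi2,\frac\pi2)$, the *quantum dot operator* is $\mathcal D_m$ acting on pairs $(u,v)\in H^1(\Omega;\mathbb C^2)$ with
$$v=i\beta\nu u\quad\text{on }\partial\Omega,\qquad \beta=\frac{\cos\theta}{1+\sin\theta}.$$
The case $\theta=0$ is the infinite-mass condition. Let $\lambda_\Omega(\theta,m)$ be the smallest nonnegative eigenvalue. For $a>0$, the first eigenvalue of the *$\bar\partial$-Robin Laplacian* is
$$\mu_\Omega(a)=\inf_{0\ne u\in H^1(\Omega;\mathbb C)}\frac{4\int_\Omega|\bar\partial u|^2+a\int_{\partial\Omega}|u|^2}{\int_\Omega|u|^2}.$$

**Conjecture** ([DMS, Conjectures 1.1 and 1.3]). *If $\Omega$ is not a disk, then $\lambda_\Omega(\theta,m)>\lambda_{B_R}(\theta,m)$ and $\mu_\Omega(a)>\mu_{B_R}(a)$ for all such $\theta,m,a$.*

This is the planar form of [AMSV, Conjecture 1.8]. The previous results are as follows.

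- Benguria, Fournais, Stockmeyer and Van Den Bosch [BFSV] proved the non-sharp bound $\lambda_\Omega(0,0)\ge\sqrt2/R$ for simply connected domains. The paper [ABLO] gave a variational principle and numerical evidence for $\theta=m=0$.
- Duran, Mas and Sanz-Perela [DMS] showed that the two forms of the conjecture are equivalent. They proved it for $a>a_0(\Omega)$ and, if $\Omega$ is simply connected, for $a<a_1(\Omega)$. Duran [Du] obtained further domain-dependent criteria.
- Ammari and Qiu [AQ] recently treated the fixed infinite-mass condition with arbitrary $m\ge0$. I have seen only excerpts of that preprint, so I claim no priority for any part of the qualitative case $\theta=0$.

In the correspondence of Section 5, the whole family $\theta=0$, $m\ge0$ gives only the range $aR\ge e_*$, where $e_*\approx1.435$ is the first positive root of $J_0=J_1$. It does not reach $0<aR<e_*$. For $m=0$, this missing range is $0<\theta<\pi/2$.

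We prove the entire conjecture, in quantitative form. Let $j\approx2.405$ be the first positive zero of $J_0$, and put
$$t(r)=\frac{J_1(r)}{J_0(r)}\quad(0<r<j),\qquad \mathcal A(\Omega)=\inf_{x}\frac{|\Omega\triangle B_R(x)|}{|\Omega|}.$$

**Theorem 1.** *For each $r_1\in(0,j)$ there is $c_1>0$ with the following property. Let $\Omega\subset\mathbb R^2$ be a bounded open Lipschitz set of area $\pi R^2$, and let $0<kR<r_1$. Then, for all $u\in H^1(\Omega;\mathbb C)$,*
$$k^2\int_\Omega|u|^2\le4\int_\Omega|\bar\partial u|^2+k\Big[t(kR)-c_1(kR)^6\mathcal A(\Omega)^2\Big]\int_{\partial\Omega}|u|^2 .$$

**Corollary 2.** *The conjecture is true. More precisely,*
$$\mu_\Omega(a)\ge\mu_{B_R}(a)\big(1+c\,\mathcal A(\Omega)^2\big),\tag{1.1}$$
$$\lambda_\Omega(\theta,m)^2-m^2\ge\big(\lambda_{B_R}(\theta,m)^2-m^2\big)\big(1+c'\mathcal A(\Omega)^2\big),\tag{1.2}$$
*where $c=c(aR)>0$ and $c'=c'(\theta,mR)>0$. The exponent $2$ in (1.1) is optimal.*

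To my knowledge the remainder is new even for $\theta=m=0$. Restricting to real $u$ recovers Bossel's inequality for the ordinary Robin Laplacian [Bo] and its planar quantitative form [BFNT].

### The critical Keller constant

Let $m>0$ and $2<p<\infty$. For $\lambda\in(-m,m)$, let $\alpha_D(\lambda,p)$ be the infimum of $\|V\|_{L^p(\mathbb R^2)}$ over all $V\ge0$ for which $\lambda$ is an eigenvalue of $\mathcal D_m-V$ on $H^1(\mathbb R^2;\mathbb C^2)$. Dolbeault, Gontier, Pizzichillo and Van Den Bosch [DGPV] introduced
$$\alpha_\star(p)=\lim_{\lambda\downarrow-m}\alpha_D(\lambda,p).$$
This is the least norm at which an eigenvalue can reach the lower continuum. They computed it in dimension one. In higher dimensions they obtained upper bounds from radial potentials and left the optimality of radial potentials open.

**Theorem 3.** *In the plane, $\alpha_\star(p)=\alpha_p(m)$, where*
$$\alpha_p(m)^p=\frac{\pi p^p}{p-1}\Big(\frac{2m}{p-2}\Big)^{p-2}.$$

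The lower bound is the new part. We do not treat the three-dimensional problems, or the symmetry of Keller optimizers for $\lambda>-m$.

### The method

Frank and Loss [FL] integrate the Schrödinger–Lichnerowicz identity against the weight $|\psi|^{-2/(d-1)}$, which is built from the spinor itself. They then discard a square and apply a sharp scalar inequality. Earlier uses of such conformal weights are in [Hi, Bä].

For a chiral spinor $u$ in the plane the identity reads
$$|\nabla u|^2-4|\bar\partial u|^2=\operatorname{div}Y,\qquad Y=\tfrac12\nabla|u|^2-2\bar u\,\bar\partial u,$$
and the Frank–Loss weight is $|u|^{-2}$. The weighted field $Y/|u|^2$ is the rotated gradient of $\arg u$, so its flux through every closed curve is quantized.

We use the winding number of $u$ on the boundary of a set that minimizes a functional involving length in the conformal metric $|u|^4dx^2$. A parity argument handles the holes. Applying a topological identity to a minimizing boundary follows Kleiner [Kl]. The comparison function $t$ is the one in Bossel's method, and penalizing by a smooth asymmetry is inspired by [BDV].

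## 2. The main lemma

Let $u$ be smooth and put $U=|u|^2$. Let $E$ be a bounded open set with $C^{1,1}$ boundary such that $u\neq0$ on $\overline E$. Orient $\partial E$ by the tangent $i\nu$, let $s$ be arclength, and let $\kappa=\partial_s\arg\nu$ be the curvature. Put
$$\phi=\frac{2\bar\partial u}{u},\qquad \kappa_u=\partial_s\arg(\nu u^2)=\kappa+2\partial_s\arg u .$$
Since $2\bar\nu\bar\partial=\partial_\nu+i\partial_s$, we have $\operatorname{Re}(\bar\nu\phi)=\partial_\nu\log|u|-\partial_s\arg u$. Equivalently, $Y\cdot\nu/U=\partial_s\arg u$. Hence
$$\partial_\nu U+\kappa U=U\big(\kappa_u+2\operatorname{Re}(\bar\nu\phi)\big).\tag{2.1}$$

For a boundary curve $\Gamma_i$, let $n_i=\frac1{2\pi}\int_{\Gamma_i}\kappa_u\,ds$. Consider a component of $E$ with outer curve $\Gamma_0$ and inner curves $\Gamma_1,\dots,\Gamma_h$. The winding number of $\nu$ is $1$ on $\Gamma_0$ and $-1$ on the other curves. The winding numbers of $u$ sum to zero, because $u$ does not vanish on the component. Therefore
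$$\text{each }n_i\text{ is an odd integer},\qquad n_0+\dots+n_h=1-h.\tag{2.2}$$
In particular, some $n_i$ is at least $1$.

Now fix a bounded open set $\Omega$ with $C^2$ boundary. Let $\tau$ be a function on the measurable subsets of $\Omega$ of positive measure. We call $\tau$ *admissible* if it has two properties.

- For each $v>0$, on the sets with $|E|\ge v$ it is bounded below by a positive constant and is Lipschitz for the distance $|E\triangle E'|$.
- If $E$ has $C^1$ boundary, there is a continuous function $\dot\tau_E$ such that the first variation of $\tau$ along any smooth inward field $X$ is $\int_{\partial E}\dot\tau_E\,X\cdot\nu\,ds$.

Let $u\in C^\infty(\mathbb R^2;\mathbb C)$, and let $f,b$ be smooth real functions on $\overline\Omega$ with $b>0$. For sets of finite perimeter, with reduced boundary $\partial^*E$, define
$$L(E)=\int_{\partial^*E}U\,ds,\qquad g=fU-\frac{4|\bar\partial u|^2}{b},\qquad F(E)=\tau(E)L(E)-\int_Eg .$$

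**Lemma 4.** *Suppose that $\tau$ is admissible and $F(\Omega)<0$. After subtracting a suitable small constant from $u$, there is a nonempty open set $E\subset\Omega$ with $C^{1,1}$ boundary such that $u\ne0$ on $\overline E$ and*
$$L(E)\,\dot\tau_E\le U\big(f+b\,\tau(E)^2-\tau(E)\,\kappa_u\big)\quad\text{a.e. on }\partial E.\tag{2.3}$$

We use the basic theory of sets of finite perimeter [Ma] and the following planar case of Tamanini's theorem [Ta]. Suppose that $E$ is bounded and that
$$P(E;B_\rho)\le P(E';B_\rho)+C\rho^2\tag{2.4}$$
for all sufficiently small disks $B_\rho$ and all $E'$ with $E\triangle E'\Subset B_\rho$. Then $E$ agrees, up to a null set, with an open set having $C^1$ boundary.

*Proof. Step 1: removing zeros.* By Sard's theorem, almost every $\zeta\in\mathbb C$ is a regular value of $u$ outside $u(\partial\Omega)$. Replace $u$ by $u-\zeta$ for a small such $\zeta$. Then $F(\Omega)<0$ still holds, and $u$ has finitely many zeros in $\overline\Omega$, all of them interior. Remove small closed disks around them. This gives a $C^2$ open set $G\subset\Omega$ with $F(G)<0$ and $U>0$ on $\overline G$.

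*Step 2: minimizing.* Minimize $F$ over subsets of $G$. The infimum is finite and negative, and $g$ is bounded. Along a minimizing sequence, therefore, the areas and hence the values of $\tau$ stay bounded away from zero. It follows that the perimeters are bounded. Compactness and lower semicontinuity give a minimizer $E$ with $|E|>0$.

*Step 3: regularity.* Minimality and admissibility give a constant $\Lambda$ such that
$$L(E)\le L(E')+\Lambda|E\triangle E'|\tag{2.5}$$
whenever $E'\subset G$ and $|E\triangle E'|\le|E|/2$.

We next remove the constraint $E'\subset G$. Modify $U$ away from $\overline G$ so that it is smooth, positive and constant near infinity. Choose a compactly supported $C^1$ field $Z$ with $|Z|\le1$ that equals the outer normal on $\partial G$. For bounded $E'$,
$$L(G)=\int_G\operatorname{div}(UZ)\le L(E'\cup G)+C|E'\setminus G|.$$
Also $L(E'\cap G)+L(E'\cup G)\le L(E')+L(G)$. Thus $L(E'\cap G)\le L(E')+C|E'\setminus G|$. So (2.5), with a larger $\Lambda$, holds without the constraint.

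Comparison with $E\setminus B_\rho$ gives $P(E;B_\rho)\le C\rho$. Since $U$ is positive and Lipschitz, (2.5) then implies (2.4). Hence $\partial E$ is a finite union of disjoint $C^1$ Jordan curves.

Apply (2.5) to the flows of $\pm X$, where $X$ is any smooth field. With $T=i\nu$ this gives
$$\Big|\int_{\partial E}\big(\nabla U\cdot X+U\,T\cdot\partial_sX\big)ds\Big|\le\Lambda\int_{\partial E}|X|\,ds .$$
So $UT$ is Lipschitz in $s$, and $\partial E$ is $C^{1,1}$.

*Step 4: first variation.* If $X\cdot\nu<0$ on $\partial E$, the forward flow of $X$ maps $E$ into itself, so it produces competitors. Write $\tau=\tau(E)$. Minimality gives
$$\int_{\partial E}\big[L(E)\dot\tau_E+\tau(\partial_\nu U+\kappa U)-g\big]X\cdot\nu\,ds\ge0 .$$
Every negative continuous function on $\partial E$ is a uniform limit of such $X\cdot\nu$. Hence the bracket is nonpositive almost everywhere. By (2.1),
$$L(E)\dot\tau_E\le U\Big(f+b\tau^2-\tau\kappa_u-\frac{|\phi+b\tau\nu|^2}{b}\Big).$$
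Discarding the square proves (2.3). ∎

## 3. A differentiable asymmetry

Let $W(z)=\min(|z|^2,400)$. For a set $E$ of area $A=\pi r^2$ with $0<r<j$, define
$$\delta(E)=\iint_{E\times E}W(x-y)\,dx\,dy-\frac{A^3}\pi .$$
Its first variation is given by the continuous function
$$\dot\delta_E(x)=2\int_EW(x-y)\,dy-\frac{3A^2}\pi .$$
We write $\langle\cdot\rangle_\Gamma$ for the arclength average over a curve $\Gamma$.

**Lemma 5.** *The following hold with a universal constant $C$.*

*(i) $\frac{\pi^2}8r^6\mathcal A(E)^2\le\delta(E)\le Cr^4$ and $|\dot\delta_E|\le Cr^2$.*

*(ii) If $E$ is enclosed by a $C^1$ Jordan curve $\Gamma$ of length $2\pi r(1+d)$ with $0\le d\le1$, then*
$$\delta(E)\le Cr^6d,\qquad\langle\dot\delta_E\rangle_\Gamma\le Cr^4d,\qquad\langle\dot\delta_E^{\,2}\rangle_\Gamma\le Cr^8d .$$

*Proof.* Let $H$ be a bounded set with barycentre $x_H$. Let $B$ be the disk of the same area centred at $x_H$, and let $r_H$ be its radius. Put
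$$e(H)=\int_H|x-x_H|^2dx-\frac{|H|^2}{2\pi}=\int_{H\triangle B}\big||x-x_H|^2-r_H^2\big|\,dx .$$
Replacing $H\setminus B$ and $B\setminus H$ by annuli adjacent to $\partial B$ shows that $e(H)\ge|H\setminus B|^2/\pi$. If $\operatorname{diam}H\le20$, then
$$\iint_{H\times H}W=\frac{|H|^3}\pi+2|H|e(H).\tag{3.1}$$

(i) The upper bounds are immediate. For the lower bound we may assume $\delta(E)\le A^3/\pi$, since $\mathcal A\le2$. Then some $x_0$ satisfies $\int_EW(x_0-y)\,dy\le2Ar^2$. Consequently $|E\cap B_{2r}(x_0)|\ge A/2$.

Take $H=E\cap B_{10}(x_0)$ and $h=|E\setminus H|$. Since $r<5/2$, points of $E\setminus H$ are at distance at least $2r$ from $B_{2r}(x_0)$. By (3.1),
$$\delta(E)\ge\frac{(A-h)^3-A^3}{\pi}+Ae(H)+4Ar^2h\ge\frac A\pi\big(h^2+|H\setminus B|^2\big)\ge\frac A{2\pi}|E\setminus B|^2 .$$
Since $|B|\le A$, we have $|E\setminus B|\ge A\,\mathcal A(E)/2$. This proves (i).

(ii) The diameter of $\Gamma$ is at most $2\pi r<20$, so we may replace $W(z)$ by $|z|^2$ and rescale to $r=1$. We use Hurwitz's Fourier argument. Parametrize $\Gamma$ counterclockwise at constant speed as $\sum c_ne^{ins}$, and translate so that $c_0=0$. The formulas for length and enclosed area give
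$$\sum n^2|c_n|^2=(1+d)^2,\qquad\sum n|c_n|^2\ge1 .$$
Since $n^2\le2n(n-1)$ for $n\ne1$, we get $\sum_{n\ne1}n^2|c_n|^2\le6d$. Thus $\big||c_1|^2-1\big|\le Cd$ and $\sum_{n\ne1}|c_n|\le C\sqrt d$. The function $w=|x|^2-1$ therefore satisfies
$$\sup_\Gamma|w|\le C\sqrt d,\qquad\langle w\rangle_\Gamma=\sum|c_n|^2-1\le3d .$$
Apply the divergence theorem to $|x|^2x$ in the region enclosed by $\Gamma$, and use $|x|^3\le1+\frac32w+\frac12w^2$. This yields
$$\frac\pi2+e(E)+\pi|x_E|^2=\int_E|x|^2dx\le\frac14\int_\Gamma|x|^3ds\le\frac\pi2+Cd .$$
So $e(E)+|x_E|^2\le Cd$. Finally,
$$\delta(E)=2\pi e(E),\qquad\dot\delta_E=2\pi\big(w-2x\cdot x_E+|x_E|^2\big)+2e(E).$$
Since $\langle x\rangle_\Gamma=0$, the three estimates follow. ∎

## 4. Proof of Theorem 1

By scaling we take $k=1$, so that $R<r_1$. By density we take $u\in C_c^\infty(\mathbb R^2)$. We may also take $\Omega$ smooth. Indeed, there are smooth bounded sets converging to $\Omega$ in measure and in perimeter [Ma], and every term of the inequality converges along such a sequence.

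Constants in this section depend only on $r_1$. Bessel's equation gives
$$rt'+t=r(1+t^2).\tag{4.1}$$
The resulting recursion shows that all Taylor coefficients of $t=r/2+r^3/16+\cdots$ are nonnegative. The series converges for $r<j$. In particular $t'-t/r\ge r^2/8$. So there is $c_0>0$ such that, on $(0,r_1]$,
$$\frac r2\le t\le Cr,\qquad\frac12\le t'\le C,\qquad\frac t{rt'}\le1-c_0r^2 .\tag{4.2}$$

For $E\subset\Omega$ with $|E|=\pi r^2$, define
$$\tau(E)=t(r)-\varepsilon\delta(E),$$
where $\varepsilon>0$ will be chosen small in terms of $r_1$ alone. By Lemma 5(i), $t/2\le\tau\le t$ for small $\varepsilon$. So $\tau$ is admissible, with
$$\dot\tau_E=\frac{t'}{2\pi r}(1-y),\qquad y=\frac{2\pi\varepsilon r\,\dot\delta_E}{t'},\qquad|y|\le C\varepsilon r^3\le\tfrac12 .$$
We claim that
$$\int_\Omega\big(U-4|\bar\partial u|^2\big)\le\tau(\Omega)L(\Omega).\tag{4.3}$$
By Lemma 5(i), this proves the theorem with $c_1=\varepsilon\pi^2/8$.

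Suppose that (4.3) fails. Then $F(\Omega)<0$ for $b=1$ and some constant $f<1$. Let $E$ be the set given by Lemma 4. From now on $r,t,t',\tau,\delta$ refer to $E$, and $q=1+t^2$. Inequality (2.3) gives
$$0<\frac{t'L(E)}{2\pi r}(1-y)<U(q-\tau\kappa_u)\quad\text{a.e. on }\partial E.\tag{4.4}$$

Let $2\pi\rho_i$ be the length of the boundary curve $\Gamma_i$. Then
$$\int_{\Gamma_i}(q-\tau\kappa_u)\,ds=2\pi(q\rho_i-\tau n_i)>0 .$$
Put
$$S_i=\frac{\rho_i^2}{q\rho_i-\tau n_i}>0,\qquad\omega_i=\big\langle\sqrt{1-y}\big\rangle_{\Gamma_i}.$$
Take square roots in (4.4), integrate over $\Gamma_i$, and apply the Cauchy–Schwarz inequality. The result is
$$\omega_i^2S_i<\frac r{t'L(E)}\int_{\Gamma_i}U\,ds .$$
Summing over all boundary curves eliminates $U$:
$$\sum_i\omega_i^2S_i<\frac r{t'} .\tag{4.5}$$
We show that (4.5) is impossible.

**Step 1: a lower bound for each component.** We have the identity
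$$q^2S_i=q\rho_i+\tau n_i+\frac{\tau^2n_i^2}{q\rho_i-\tau n_i}.$$
Together with $(q\rho_i-2\tau n_i)^2\ge0$, it gives the two bounds
$$q^2S_i\ge q\rho_i+\tau n_i,\qquad q^2S_i\ge4\tau n_i .\tag{4.6}$$
Since $qr-t=rt'$ by (4.1), the same algebra and (4.2) give
$$q^2\frac r{t'}=qr+t+\frac{t^2}{rt'}\le qr+2t-\frac{c_0}2r^3 .\tag{4.7}$$

Consider a component of $E$ with outer curve $\Gamma_0$ and inner curves $\Gamma_1,\dots,\Gamma_h$. We claim that
$$q^2\sum_{i=0}^hS_i\ge\begin{cases}q\rho_0+\tau&\text{if }n_0=1,\\ q\rho_0+3\tau&\text{if }n_0\ne1.\end{cases}\tag{4.8}$$
For $n_0\ge1$ this follows from the first bound in (4.6), because $n_0$ is odd.

Suppose that $n_0\le-1$. By (2.2), $\sum_{i\ge1}(n_i+1)=1-n_0$. No $n_i$ is zero. So each term $n_i+1$ is nonpositive if $n_i<0$, and at most $2n_i$ if $n_i>0$. The positive $n_i$ therefore sum to at least $(1-n_0)/2$. Use the first bound in (4.6) on $\Gamma_0$ and the second on the curves with $n_i>0$:
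$$q^2\sum_{i=0}^hS_i\ge q\rho_0+\tau n_0+2\tau(1-n_0)\ge q\rho_0+3\tau .$$
This proves (4.8).

**Step 2: reduction to one short curve.** By the isoperimetric inequality, the numbers $\rho_0$ of all components sum to at least $r$. Also $qr\ge t\ge\tau$. Suppose that $E$ is disconnected, or that it is connected with $n_0\ne1$ or $\rho_0>2r$. In each case (4.8) gives
$$q^2\sum_iS_i\ge qr+2\tau .$$
Since $\omega_i^2\ge1-C\varepsilon r^3$ and $\tau\ge t-C\varepsilon r^4$, we obtain
$$q^2\sum_i\omega_i^2S_i\ge qr+2t-C\varepsilon r^4 .$$
For small $\varepsilon$ this contradicts (4.5) and (4.7).

**Step 3: the remaining case.** Now $E$ is connected, $n_0=1$, and $\rho_0=r(1+d)$ with $0\le d\le1$. For $|y|\le\frac12$ we have $\sqrt{1-y}\ge1-y/2-y^2$. Lemma 5(ii) therefore gives
$$\omega_0^2\ge2\omega_0-1\ge1-\langle y\rangle_{\Gamma_0}-2\langle y^2\rangle_{\Gamma_0}\ge1-C\varepsilon r^5d .$$
By (4.1), (4.2) and Lemma 5(ii),
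$$\frac{q\rho_0-\tau}{rt'}=1+\Big(1+\frac t{rt'}\Big)d+\frac{\varepsilon\delta}{rt'}\le1+2d-c_0r^2d+C\varepsilon r^5d .$$
Inequality (4.5) implies $\omega_0^2(1+d)^2<(q\rho_0-\tau)/(rt')$. Combining these three estimates gives
$$0<\big(C\varepsilon r^5-c_0r^2\big)d .$$
This is false for small $\varepsilon$, including when $d=0$. So (4.3) holds. ∎

## 5. Proof of Corollary 2

**The $\bar\partial$-Robin eigenvalue.** Let $k_0\in(0,j/R)$ be the unique solution of $k_0t(k_0R)=a$. On $B_R$, the function $J_0(k_0|x|)$ has Rayleigh quotient $k_0^2$. By Theorem 1, $\mu_{B_R}(a)=k_0^2$.

Fix $r_1\in(k_0R,j)$ and take $k=k_0(1+c\mathcal A(\Omega)^2)$. If $c=c(aR)>0$ is small, then $kR<r_1$ and
$$k\big[t(kR)-c_1(kR)^6\mathcal A(\Omega)^2\big]\le a .$$
Theorem 1 gives $\mu_\Omega(a)\ge k^2$, which implies (1.1). A $C^2$ domain with $\mathcal A=0$ is a disk, so the inequality in the conjecture is strict.

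To see that the exponent is optimal, transport $B_R$ and $J_0(k_0|x|)$ by $\operatorname{diag}(e^s,e^{-s})$. The resulting Rayleigh quotient is smooth and even in $s$, so it equals $k_0^2+O(s^2)$. The asymmetry of the ellipse is comparable to $|s|$.

**The Dirac eigenvalue.** Let $(u,v)$ be an eigenfunction with eigenvalue $\lambda\ge0$, so that
$$-2i\bar\partial u=(\lambda+m)v,\qquad-2i\partial v=(\lambda-m)u .$$
Integration by parts and the boundary condition give
$$(\lambda-m)\int_\Omega|u|^2=\beta\int_{\partial\Omega}|u|^2+(\lambda+m)\int_\Omega|v|^2 .$$
If $\lambda\le m$, this makes $u$ holomorphic with zero trace, so $u=0$. Then $v$ is antiholomorphic with zero trace, so $v=0$ too. Hence $\lambda>m$, and the first equation shows that $u\not\equiv0$. Multiplying the identity by $\lambda+m$ gives
$$\lambda^2-m^2\ge\mu_\Omega\big(\beta(\lambda+m)\big).\tag{5.1}$$

The function
$$\lambda\mapsto\sqrt{\frac{\lambda-m}{\lambda+m}}\;t\big(R\sqrt{\lambda^2-m^2}\big)$$
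increases strictly from $0$ to $\infty$ on $\big(m,\sqrt{m^2+j^2/R^2}\big)$. Let $\lambda_0$ be the point where it equals $\beta$. Then $\lambda_0$ is an eigenvalue on $B_R$, with $u=J_0\big(\sqrt{\lambda_0^2-m^2}\,|x|\big)$. Moreover $\mu_{B_R}(a)=\lambda_0^2-m^2$ for $a=\beta(\lambda_0+m)$.

If $\lambda<\lambda_0$, then $k=\sqrt{\lambda^2-m^2}$ satisfies $kt(kR)<\beta(\lambda+m)$. Thus $\mu_{B_R}(\beta(\lambda+m))>k^2$, which contradicts (5.1) and (1.1). So $\lambda\ge\lambda_0$ on every domain of area $\pi R^2$, and in particular $\lambda_0=\lambda_{B_R}(\theta,m)$.

Since $\mu_\Omega$ is nondecreasing, (5.1) now gives $\lambda^2-m^2\ge\mu_\Omega(\beta(\lambda_0+m))$. Applying (1.1) proves (1.2). ∎

## 6. Proof of Theorem 3

**Lower bound.** Fix $0<\alpha<\alpha_1<\alpha_p(m)$. Define an increasing function $T\ge0$ on $[0,\alpha^p]$ by
$$N=\alpha_1^p\Big(1-\big(1+T(N)^2\big)^{1-p}\Big).$$
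For $N>0$ it satisfies
$$T'=\frac{(1+T^2)^p}{2(p-1)\alpha_1^p\,T}.\tag{6.1}$$
Choose $\varepsilon>0$ so small that
$$m'=m-\tfrac\varepsilon2\big(1+T(\alpha^p)^2\big)$$
is positive and $\alpha_p(m')>\alpha_1$. We claim that
$$\int_{\mathbb R^2}\Big(\frac{4|\bar\partial u|^2}{V+\varepsilon}+(2m-\varepsilon-V)|u|^2\Big)\ge0\tag{6.2}$$
for all $u\in H^1(\mathbb R^2)$ and all $V\ge0$ with $\|V\|_p\le\alpha$.

Suppose not. By approximation we may assume that $u$ is smooth and compactly supported in a disk $\Omega$. We may also assume that $V$ is smooth and positive on $\overline\Omega$, with $\int_\Omega V^p<\alpha^p$. Take
$$f=V+\varepsilon-2m,\qquad b=V+\varepsilon,\qquad\tau(E)=T\Big(\int_EV^p\Big).$$
This $\tau$ is admissible, with $\dot\tau_E=T'V^p$. Since $L(\Omega)=0$, we have $F(\Omega)<0$.

Let $E$ be the set given by Lemma 4, and write $\tau=\tau(E)$, $L=L(E)$ and $q=1+\tau^2$. Then $f+b\tau^2\le qV-2m'$. Using (2.3) and the inequality $x-z\le x_+^2/(4z)$ for $z>0$, we get
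$$\tau\kappa_u\le qV-2m'-\frac{T'LV^p}U\le\frac U{4T'L}\,\frac{(qV-2m')_+^2}{V^p}.$$
As a function of $V>0$, the last fraction is largest at $V=2m'p/((p-2)q)$. Its maximum is
$$\frac{4\pi q^p}{(p-1)\alpha_p(m')^p}.$$
By (6.1), it follows that
$$\kappa_u\le2\pi\,\frac{\alpha_1^p}{\alpha_p(m')^p}\,\frac UL\quad\text{a.e. on }\partial E .$$
Integrating over any boundary curve gives $n_i<1$. But (2.2) shows that some $n_i\ge1$. This contradiction proves (6.2).

Now let $\lambda\in(-m,m)$ be an eigenvalue of $\mathcal D_m-V$ with eigenfunction $(u,v)$, where $V\ge0$ and $\|V\|_p\le\alpha$. Then $v=-2i\bar\partial u/(V+m+\lambda)$, so $u\not\equiv0$. Testing the other equation with $u$ gives
$$\int_{\mathbb R^2}\Big(\frac{4|\bar\partial u|^2}{V+m+\lambda}+(m-\lambda-V)|u|^2\Big)=0 .$$
For fixed $u$ the left side is strictly decreasing in $\lambda$, so (6.2) forces $\lambda\ge-m+\varepsilon$. Thus $\alpha_D(\lambda,p)\ge\alpha$ for $\lambda<-m+\varepsilon$. Since $\alpha<\alpha_p(m)$ was arbitrary, $\alpha_\star(p)\ge\alpha_p(m)$.

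**Upper bound.** We use the explicit radial threshold solution from [DGPV]. With $\gamma=2m/(p-2)$, put
$$V_0=\frac{p\gamma}{1+\gamma^2|z|^2},\qquad\psi_0=(1+\gamma^2|z|^2)^{-p/2}\begin{pmatrix}1\\i\gamma z\end{pmatrix}.$$
Direct computation gives $\psi_0\in H^1$, $(\mathcal D_m+m)\psi_0=V_0\psi_0$ and $\|V_0\|_p=\alpha_p(m)$.

The Birman–Schwinger operator $K_\lambda=\sqrt{V_0}\,(\mathcal D_m-\lambda)^{-1}\sqrt{V_0}$ is compact and self-adjoint. If $\sigma>0$ is one of its eigenvalues, then $\lambda$ is an eigenvalue of $\mathcal D_m-V_0/\sigma$ [DGPV, Lemma 2.3 and Proposition 2.4].

Let $\chi=\sqrt{V_0}\,\psi_0$. For $|x|\ge m$ and $-m<\lambda\le0$ we have $|x+m|\le2|x-\lambda|$. The spectral theorem and dominated convergence therefore give, as $\lambda\downarrow-m$,
$$\langle\chi,K_\lambda\chi\rangle=\Big\langle\psi_0,\frac{(\mathcal D_m+m)^2}{\mathcal D_m-\lambda}\psi_0\Big\rangle\longrightarrow\langle\psi_0,(\mathcal D_m+m)\psi_0\rangle=\|\chi\|_2^2 .$$
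So the largest eigenvalue $\sigma_\lambda$ of $K_\lambda$ satisfies $\liminf_{\lambda\downarrow-m}\sigma_\lambda\ge1$. Since $\alpha_D(\lambda,p)\le\|V_0\|_p/\sigma_\lambda$, we conclude that $\alpha_\star(p)\le\alpha_p(m)$. ∎
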